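\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{propx}[thmx]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}

\title[Divisible affine domains beyond rank one]{Divisible affine domains with parallel volume beyond rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

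\begin{abstract}
Let $\Omega\subset\R^d$ be a domain divided by a discrete group of volume-preserving affine maps, and let $H$ be the Zariski closure of its linear part. The Kleinian Markus conjecture predicts that $\Omega=\R^d$. We prove this in four cases: when the simple factors of $H$ have real rank at most one, whatever its radical; when $H$ is reductive and its Weyl group contains $-1$; when $d=3$; and when $\Omega$ is convex. In particular, closed Kleinian flat pseudo-Riemannian manifolds of signature $(2,n)$ are complete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed manifold modelled on affine space need not be complete, as the quotient of $\R^d\setminus\{0\}$ by a homothety shows. The \emph{Markus conjecture} predicts that it is complete as soon as it has \emph{parallel volume}, meaning that its holonomy lies in $\SL_d(\R)\ltimes\R^d$.

This paper is mainly concerned with \emph{Kleinian} manifolds $\Gamma\backslash\Omega$. Here $\Omega\subset\R^d$ is a domain (a nonempty connected open set), and $\Gamma$ is a discrete group of affine maps that \emph{divides} $\Omega$: its action on $\Omega$ is free, properly discontinuous and cocompact. For these manifolds the prediction, known as the \emph{Kleinian Markus conjecture}, is that $\Gamma\leq\SL_d(\R)\ltimes\R^d$ forces $\Omega=\R^d$. We write $L(\gamma)$ for the linear part of an affine map $\gamma$.

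\subsection{State of the art}

Without the Kleinian assumption, completeness was proved for nilpotent holonomy by Fried, Goldman and Hirsch \cite{FGH}, and for solvable holonomy of rank at most $d$ by Goldman and Hirsch \cite{GH86}. Carri\`ere \cite{Car} treated linear holonomy of discompacity one, which covers flat Lorentzian manifolds.

In the Kleinian setting, Tholozan \cite{Tho} settled the standard representations of $\mathrm U(n,1)$ and $\SO(3,\C)$. The closest work to ours is that of Diaf, Galiay and Hanounah. In \cite{DGH} they prove the conjecture when $\Gamma$ is virtually solvable, and when $L(\Gamma)$ lies in a semisimple group of real rank one. In \cite{DGH22} they prove it for $\SO(2,2)$. They describe the conjecture as open in every dimension $d\geq3$, and the three-dimensional results quoted in \cite{DGH} assume that the linear holonomy is not Zariski dense in $\SL_3(\R)$.

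For convex domains, Jo and Kim \cite{JK} proved the conjecture when $d\leq5$, and in higher dimensions under a hypothesis on the identity component of the automorphism group.

\subsection{Main results}

The \emph{simple factors} of a real algebraic group are the simple ideals of the quotient of its Lie algebra by the solvable radical. Our first result contains both main theorems of \cite{DGH} and the completeness theorem of \cite{DGH22}.

\begin{thmx}\label{thm:factors}
Let $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divide a domain $\Omega$, and let $H$ be the Zariski closure of $L(\Gamma)$. If every simple factor of $H$ has real rank at most one, then $\Omega=\R^d$ and $\Gamma$ is virtually polycyclic.
\end{thmx}

Neither the number of factors nor the radical is restricted. For example, $L(\Gamma)$ may be any subgroup of the group of unimodular block triangular matrices with diagonal blocks of size at most two. The next result allows simple factors of any rank.

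\begin{thmx}\label{thm:reductive}
Let $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divide a domain $\Omega$. Suppose that the Zariski closure $H$ of $L(\Gamma)$ is reductive, and that some element of $H$ acts as $-1$ on the Lie algebra of a maximal $\R$-split torus of $H$. Then $\Omega=\R^d$.
\end{thmx}

The hypothesis holds, in every representation, for each semisimple group whose restricted root system has no component of type $A_n$ or $D_{2n+1}$ with $n\geq2$, or of type $E_6$. Examples are $\Sp(2n,\R)$, $\mathrm{SU}(p,q)$, $\Sp(p,q)$, and $\SO(p,q)$ unless $p=q$ is odd. In rank two, the two theorems combine into a statement with no density assumption.

\begin{corx}\label{cor:ranktwo}
Let $G\leq\SL_d(\R)$ be a reductive algebraic group of real rank two, with restricted root system of type $B_2$ or $BC_2$. Then $\R^d$ is the only domain divided by a subgroup of $G\ltimes\R^d$. In particular, for every $n$, closed Kleinian flat pseudo-Riemannian manifolds of signature $(2,n)$ are complete.
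\end{corx}

The corollary also applies to $\mathrm U(2,n)$, $n\geq2$, and to $\Sp(4,\R)$. The smallest group that escapes both theorems is $\SL_3(\R)$, and we handle its standard representation by a separate argument.

\begin{thmx}\label{thm:three}
The Kleinian Markus conjecture holds in dimension three.
\end{thmx}

Our last result removes the restrictions of \cite{JK}. It needs no Kleinian assumption.

\begin{thmx}\label{thm:convex}
The holonomy of a closed connected affine $d$-manifold with parallel volume preserves no nonempty convex set other than $\R^d$. In particular, the Markus conjecture holds for quotients of convex domains in every dimension.
\end{thmx}

We do not prove the Kleinian Markus conjecture in full. The first cases left open are in dimension four, where $H$ has a simple factor $\mathfrak{sl}_3(\R)$ or $\mathfrak{sl}_4(\R)$.

\subsection{Outline of the proof}

Say that a point $y$ has a \emph{proper orbit} under $\Gamma$ if, for each compact set $B$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma y\in B$. The following observation concerns compact subsets of $\R^d$, including those that meet $\partial\Omega$.

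\begin{propx}\label{prop:orbit}
If $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divides $\Omega$, then almost every point of $\Omega$ has a proper orbit in $\R^d$.
\end{propx}

For Theorem \ref{thm:factors}, we show that one proper orbit already forces $\Gamma$ to act properly on $\R^d$. We argue by induction on homogeneous spaces of algebraic groups and compare cohomological dimensions. This scheme comes from work on the Auslander conjecture, where properness is a hypothesis; see Tomanov \cite{Tom}, who treats the same class of groups.

For Theorem \ref{thm:reductive}, we follow Carri\`ere in studying degenerating ellipsoids. Choose a $\Gamma$-invariant Riemannian metric $|\cdot|_x$ on $\Omega$ whose volume is Lebesgue measure. Let $\sigma_1(x)\geq\dots\geq\sigma_d(x)$ be the semi-axes of its unit ball at $x$, measured in any fixed Euclidean norm.

\begin{propx}\label{prop:boundary}
Let $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divide $\Omega\neq\R^d$. There exist an integer $1\leq p<d$, a $p$-dimensional linear subspace $E$ and a sequence $x_n\in\Omega$ converging to a point $y$, such that:
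\begin{enumerate}
\item $\inf_n\sigma_p(x_n)>0$, $\sigma_{p+1}(x_n)\to0$, and the span of the $p$ longest axes at $x_n$ converges to $E$;
\item $y+E\subset\partial\Omega$;
\item $E+L(\gamma)E\neq\R^d$ for every $\gamma\in\Gamma$.
\end{enumerate}
\end{propx}

The use of transversality in (3) goes back to \cite{Tho,DGH22,DGH}. The new point is to choose a sequence along which as many axes as possible collapse. This gives a whole affine subspace in the boundary, with no hypothesis on $L(\Gamma)$.

For Theorem \ref{thm:convex}, we push an equivariant map onto the boundary of the convex set, where its Jacobian vanishes. For Theorem \ref{thm:three}, we show that Zariski density produces an invariant family of non-crossing half-planes outside $\Omega$. They play the role of the wings of Drumm's crooked planes \cite{Dru}, and their existence is an analogue of Margulis's sign condition \cite{Mar83}. Together with a proper orbit, they yield a line subbundle in a plane bundle of nonzero Euler number, which is impossible.

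\subsection{Organization of the paper}

Section \ref{sec:convex} contains the volume arguments, including Proposition \ref{prop:orbit} and Theorem \ref{thm:convex}. Theorem \ref{thm:factors} is proved in Section \ref{sec:factors}. Proposition \ref{prop:boundary}, Theorem \ref{thm:reductive} and Corollary \ref{cor:ranktwo} are proved in Section \ref{sec:reductive}, and Theorem \ref{thm:three} in Section \ref{sec:three}.

\section{The convex case}\label{sec:convex}

This section draws two consequences from parallel volume and then proves Theorem \ref{thm:convex}.

\subsection{Volume results}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
Let $\mathcal D\subset\Omega$ be a measurable fundamental domain and $B\subset\R^d$ a ball. Since $\Gamma$ preserves Lebesgue measure,
$$
\int_{\mathcal D}\#\{\gamma:\gamma y\in B\}\,dy
=\sum_{\gamma\in\Gamma}\operatorname{vol}(\gamma\mathcal D\cap B)
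=\operatorname{vol}(\Omega\cap B)<\infty .
$$
So the integrand is finite almost everywhere. Apply this to a sequence of balls exhausting $\R^d$.
\end{proof}

The next lemma is a Lipschitz form of the nonvanishing of the top exterior power of the radiance obstruction of Goldman and Hirsch \cite{GH84}.

\begin{lemma}\label{lem:volume}
Let $M$ be a closed connected affine $d$-manifold with parallel volume. If $f\colon\widetilde M\to\R^d$ is locally Lipschitz and equivariant under the holonomy, then its image has positive measure.
\end{lemma}

\begin{proof}
Let $\omega$ be the standard volume form and $\dev$ the developing map. The form $f^*\omega$ descends to $M$. If $f$ is smooth, the straight-line homotopy from $\dev$ to $f$ is equivariant, so Stokes' theorem gives $\int_Mf^*\omega=\operatorname{vol}(M)$. In general, $f-\dev$ is a Lipschitz vector field on $M$, and approximating it in $W^{1,d}$ by smooth fields gives the same identity. Thus the Jacobian of $f$ is nonzero on a set of positive measure, and the area formula concludes.
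\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

\begin{proof}
A partition of unity on $M$ gives a smooth equivariant map from $\widetilde M$ to any nonempty invariant convex set. By Lemma \ref{lem:volume}, every such set has nonempty interior.

Suppose that $K\neq\R^d$ is such a set. Its closure is still proper, so we take $K$ closed. Let $R=\{v:K+v\subset K\}$ be its recession cone, and put $R_0=R\cap(-R)$. If $R=R_0$, the image of $K$ in $\R^d/R_0$ is compact. The preimage of its centroid is then an invariant proper affine subspace, which is impossible because it has empty interior.

Hence $(-R)\setminus R_0$ is nonempty. It is convex, disjoint from $R$, and invariant under the linear holonomy. Choose smooth equivariant maps
$$
f\colon\widetilde M\to\operatorname{int}K,\qquad v\colon\widetilde M\to(-R)\setminus R_0 .
$$
As $v(x)\notin R$, the ray $f(x)+tv(x)$ reaches $\partial K$ at a finite time $\tau(x)>0$. Write $K=\bigcap_i\{\xi_i\leq b_i\}$, with linear forms $\xi_i$ of norm one. Then
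$$
\frac1{\tau(x)}=\sup_i\frac{\xi_i(v(x))}{b_i-\xi_i(f(x))} .
$$
The denominators are at least $\dist(f(x),\partial K)$, so $\tau$ is locally Lipschitz. The map $f+\tau v$ is therefore locally Lipschitz and equivariant, with image in the null set $\partial K$. This contradicts Lemma \ref{lem:volume}.
\end{proof}

\section{The case of rank-one factors}\label{sec:factors}

Here we deduce Theorem \ref{thm:factors} from a properness criterion on homogeneous spaces. For algebraic groups, connectedness and quotients are meant in the algebraic sense.

\subsection{Preliminary results}

We write $\cd$ for cohomological dimension over $\R$; see \cite[Chapter VIII]{Bro}. It is subadditive in extensions, and is unchanged on passing to a subgroup of finite index or to the quotient by a finite normal subgroup. A group acting freely and properly discontinuously on a contractible $m$-manifold has $\cd\leq m$, with equality exactly when the action is cocompact.

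\begin{fact}[Goldman--Hirsch \cite{GH84,GH86}]\label{fact:GH}
If $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divides a domain, then $\cd\Gamma\geq d$, and the unipotent radical of the Zariski closure of $\Gamma$ is transitive on $\R^d$.
\end{fact}

Indeed, the volume form defines a class in $H^d(\Gamma;\R)$ that pulls back to the volume class of $\Gamma\backslash\Omega$. The Zariski closure is transitive by \cite{GH86}, and its reductive Levi subgroups have fixed points.

\begin{fact}[Auslander]\label{fact:Aus}
A discrete Zariski dense subgroup of a real algebraic group $G$ has discrete image in the quotient of $G$ by its solvable radical.
\end{fact}

By \cite[Theorem 8.24]{Rag}, the closure of the image has solvable identity component. Zariski density makes its Lie algebra an ideal, which is therefore zero.

For a real semisimple Lie algebra $\s$, let $m(\s)$ be the dimension of the associated symmetric space of noncompact type. Compact factors contribute zero.

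\begin{lemma}\label{lem:dim}
Let $\s$ be semisimple with simple factors of real rank at most one, and let $T$ be a faithful real $\s$-module. Then $m(\s)\leq\dim T$. If equality holds, then $\s\cong\mathfrak{sl}_2(\R)^r$, the irreducible summands of $T$ have the form $\R^2$ or $\R^2\otimes\R^2$, and each factor acts nontrivially on exactly one summand.
\end{lemma}

\begin{proof}
The simple algebras of rank one, with the least dimension of a nontrivial real module, are as follows.
$$
\begin{array}{c|ccccc}
&\mathfrak{sl}_2(\R)&\mathfrak{so}(n,1)&\mathfrak{su}(n,1)&\mathfrak{sp}(n,1)&\mathfrak f_{4(-20)}\\
&&n\geq3&n\geq2&n\geq2&\\ \hline
m&2&n&2n&4n&16\\
\text{least dimension}&2&n+1&2n+2&4n+4&26
\end{array}
$$
Let $T'$ be an irreducible summand. Suppose that the noncompact factors acting nontrivially on it are $\s_1,\dots,\s_q$, with $q\geq1$ and $m(\s_1)$ the largest. None of them has a nonzero invariant vector in $T'$. Hence the product of the split tori of $\s_2,\dots,\s_q$ has a weight that is nonzero on each factor, and so at least $2^{q-1}$ weights by Weyl symmetry. Each weight space is a nontrivial $\s_1$-module. Therefore
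$$
\dim T'\geq2^{q-1}m(\s_1)\geq m(\s_1)+\dots+m(\s_q).
$$
Equality throughout requires $q\leq2$ and $\s_i\cong\mathfrak{sl}_2(\R)$ for all $i$. Then $T'$ is $\R^2$ or $\R^2\otimes\R^2$. These modules have commutant $\R$, so compact factors act trivially on them. Summing over the summands proves the lemma.
\end{proof}

The equality case will be excluded by the following lemma.

\begin{lemma}\label{lem:surface}
Let $\Gamma\leq\SL_2(\R)\ltimes\R^2$ be torsion-free, and suppose that $L$ maps it isomorphically onto a cocompact lattice. Then $\Gamma$ has no proper orbit in $\R^2$.
\end{lemma}

\begin{proof}
Choose a continuous equivariant map $f\colon\SL_2(\R)\to\R^2$ that factors through the hyperbolic plane, so that $f(-g)=f(g)$. Suppose that $y$ has a proper orbit, and set
$$
s(g)=(s_1(g),s_2(g))=g^{-1}(y-f(g)).
$$
This map is odd. It is also proper, since $s(L(\gamma)g)=g^{-1}(\gamma^{-1}y-f(g))$.

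For $a=\operatorname{diag}(2,1/2)$ we have $s(ga)=a^{-1}s(g)+b(g)$, where $b(g)=(ga)^{-1}(f(g)-f(ga))$ is $L(\Gamma)$-invariant and hence bounded. Thus $s_1(ga^n)$ is bounded for $n\geq0$, and
$$
s_2(ga^n)=2^n\varphi(g)+O(1),\qquad
\varphi(g)=s_2(g)+\sum_{j\geq0}2^{-j-1}b_2(ga^j).
$$
The function $\varphi$ is continuous and odd on the connected group $\SL_2(\R)$, so it vanishes at some $g$. Then $s(ga^n)$ is bounded, contradicting properness.
\end{proof}

\subsection{General properness result}

\begin{prop}\label{prop:proper}
Let $X$ be an algebraic homogeneous space of a real algebraic group $G$, with an invariant volume form. Suppose that the unipotent radical $U$ of $G$ is transitive on $X$, and that the simple factors of $G$ have real rank at most one. Let $\Gamma\leq G$ be finitely generated and Zariski dense, with $\cd\Gamma\geq\dim X$. If some $y\in X$ has a proper orbit, then $\Gamma$ is virtually polycyclic and acts properly discontinuously on $X$.
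\end{prop}

\begin{proof}
We use induction on $\dim X$. If $X$ is a point, $\Gamma$ is finite. Assume $\dim X>0$. The proper orbit shows that $\Gamma$ meets the kernel of the action in a finite group. Dividing by this kernel and passing to finite index, we may assume that $G$ is connected and acts faithfully, and that $\Gamma$ is torsion-free. The proper orbit also shows that $\Gamma$ is discrete.

Since $G=UG_y$, the stabilizer $G_y$ contains a reductive Levi subgroup $F$ of $G$. Every reductive subgroup of $G$ is conjugate into $F$ \cite{Mos56}. A normal reductive subgroup therefore fixes every point of $X$, and so
\begin{equation}\label{eq:normal}
G\text{ has no nontrivial normal reductive subgroup.}
\end{equation}
Exponentiating an $F$-invariant complement to the isotropy algebra in $\mathfrak u$ linearizes $F$ near $y$. Hence $F$ acts faithfully on $T=T_yX$.

\smallskip\noindent\emph{Case 1: $\Gamma\cap U\neq1$.}
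Let $N$ be the Zariski closure of $\Gamma_N=\Gamma\cap U$. It is normal in $G$, and $\Gamma_N$ is a cocompact lattice in it \cite[Theorem 2.1]{Rag}. The orbit map $N\to X$ at $y$ is then proper. So $N_y$ is compact and unipotent, hence trivial. By normality $N$ acts freely, and $X\to N\backslash X$ is a principal $N$-bundle.

Consider the action of $\Gamma/\Gamma_N\leq G/N$ on $N\backslash X$. The image of $y$ has a proper orbit, because $\Gamma_N$ is cocompact in $N$. Moreover,
$$
\cd(\Gamma/\Gamma_N)\geq\cd\Gamma-\dim N\geq\dim(N\backslash X).
$$
Finally, $\Gamma$ normalizes a lattice of $N$, so the connected group $G$ acts on $\mathfrak n$ with determinant one. The quotient thus has an invariant volume form. By induction, $\Gamma/\Gamma_N$ is virtually polycyclic and acts properly on $N\backslash X$. Both conclusions follow for $\Gamma$ acting on $X$.

\smallskip\noindent\emph{Case 2: $\Gamma\cap U=1$.}
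We show that this case does not occur. Let $R$ be the solvable radical of $G$. Since $[G,R]\subset U$, the group $\Gamma\cap R$ is central in $\Gamma$, hence in $G$. By \eqref{eq:normal}, the center of $G$ is unipotent and lies in $U$. So $\Gamma\cap R=1$, and Fact \ref{fact:Aus} embeds $\Gamma$ discretely in $G/R$. With $\s=[\mathfrak f,\mathfrak f]$, Lemma \ref{lem:dim} gives
$$
\dim X\leq\cd\Gamma\leq m(\s)\leq\dim X .
$$
We are therefore in the equality case of that lemma, and $\Gamma$ is a cocompact lattice in $G/R$.

After passing to finite index, write $\Gamma=\Gamma_1\times\Gamma'$ and correspondingly $\s=\s_1\oplus\s'$, where $\s_1\neq0$ and $\Gamma_1$ is an irreducible lattice. Let $G_1$ and $G'$ be the Zariski closures of $\Gamma_1$ and $\Gamma'$ in $G$, which we may take connected. They are commuting normal subgroups, and their Lie algebras contain $\s_1$ and $\s'$ respectively. By normality, $G_1=F_1\ltimes U_1$ with $F_1=F\cap G_1$ and $U_1=U\cap G_1$. By \eqref{eq:normal}, $U_1\neq1$. Now every real linear representation of an irreducible lattice of higher rank has semisimple Zariski closure \cite[Theorem IX.6.15]{Mar91}. Hence $\s_1\cong\mathfrak{sl}_2(\R)$.

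Let $X_1=G_1y=U_1y$ and $T_1=T_yX_1$. Then $T_1$ is a nonzero $\s$-submodule of $T$, and $\s'$ acts trivially on it because $G'$ centralizes $U_1$. By Lemma \ref{lem:dim}, $T_1$ is the standard module $\R^2$ of $\s_1$. Since $[F_1,U]\subset U_1$, the group $F_1$ acts trivially on $T/T_1$, and therefore with determinant one on $T_1$.

Let $\mathfrak i\subset\mathfrak u_1$ be the isotropy algebra of $y$. The subspace $\mathfrak i+[\mathfrak u_1,\mathfrak u_1]$ is $\s_1$-invariant, and it is proper because $\mathfrak u_1$ is nilpotent. As $T_1=\mathfrak u_1/\mathfrak i$ is irreducible, we get $[\mathfrak u_1,\mathfrak u_1]\subset\mathfrak i$. Thus $X_1$ is an affine plane on which $U_1$ acts by translations and $G_1$ acts through $\SL_2(\R)\ltimes\R^2$. The linear part maps $\Gamma_1$ isomorphically onto a cocompact lattice. Since $y$ has a proper orbit, this contradicts Lemma \ref{lem:surface}.
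\end{proof}

\subsection{Proof of Theorem \ref{thm:factors}}

\begin{proof}
The group $\Gamma$ is finitely generated, being a quotient of $\pi_1(\Gamma\backslash\Omega)$. Its Zariski closure has the same simple factors as $H$. By Fact \ref{fact:GH} and Proposition \ref{prop:orbit}, we can apply Proposition \ref{prop:proper} with $X=\R^d$. So $\Gamma$ is virtually polycyclic and acts properly on $\R^d$. Then $\Omega$ is a locally finite union of translates of a compact set. It is closed as well as open, so $\Omega=\R^d$.
\end{proof}

\section{The reductive case}\label{sec:reductive}

We now prove Proposition \ref{prop:boundary} and its consequences. For the rest of the paper, $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divides $\Omega$, the set $\mathcal C\subset\Omega$ is compact with $\Gamma\mathcal C=\Omega$, and $|\cdot|_x$ is the invariant metric of the introduction. By cocompactness, there is $\varepsilon>0$ such that, for all $x\in\Omega$,
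\begin{equation}\label{eq:slow}
|v|_x\leq\varepsilon\quad\Longrightarrow\quad
x+v\in\Omega\ \text{ and }\ \tfrac12|\cdot|_x\leq|\cdot|_{x+v}\leq2|\cdot|_x .
\end{equation}

\subsection{General boundary result}

A \emph{flat piece} is a relatively open subset of an affine subspace. Two flat pieces are \emph{transverse} if their directions span $\R^d$. A flat piece $\Delta$ is \emph{approachable} if each of its points has a neighborhood $\Delta_0$ in $\Delta$ whose inclusion in $\R^d$ is a uniform limit of affine maps $\Delta_0\to\Omega$. The following principle is the one used in \cite{Tho,DGH22,DGH}.

\begin{lemma}\label{lem:transverse}
An approachable flat piece is disjoint from every flat piece in $\R^d\setminus\Omega$ that is transverse to it.
\end{lemma}

\begin{proof}
A transverse intersection persists under small affine perturbations. It would give a point lying both in $\Omega$ and in its complement.
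\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
By \eqref{eq:slow}, $\varepsilon\sigma_d(x)\leq\dist(x,\partial\Omega)$. So there is a smallest $p<d$ such that $\sigma_{p+1}$ tends to zero along some bounded sequence in $\Omega$. We have $p\geq1$, since the product of the $\sigma_i$ is constant. By minimality,
\begin{equation}\label{eq:lower}
\sigma_p\text{ has a positive lower bound on each bounded subset of }\Omega .
\end{equation}
When $\sigma_p(x)>\sigma_{p+1}(x)$, let $E(x)$ be the span of the $p$ longest axes. For every vector $u$,
\begin{equation}\label{eq:dist}
\dist(u,E(x))\leq\sigma_{p+1}(x)\,|u|_x .
\end{equation}
Call $(y,E)$ a \emph{limit pair} if there are $x_n\in\Omega$ with $x_n\to y$, $\sigma_{p+1}(x_n)\to0$ and $E(x_n)\to E$. Limit pairs exist by compactness, which gives (1). They satisfy $y\in\partial\Omega$, since $\sigma_{p+1}$ is continuous and positive on $\Omega$.

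Let $B$ be an open ball, and let $\delta>0$ be a lower bound for $\sigma_p$ on $B\cap\Omega$. Suppose that $(y,E)$ is a limit pair with $y\in B$. For large $n$ and $v\in E(x_n)$ we have $|v|_{x_n}\leq|v|/\delta$, so
\begin{equation}\label{eq:discs}
x_n+\{v\in E(x_n):|v|\leq\varepsilon\delta\}\subset\Omega .
\end{equation}
We claim that $(y+v,E)$ is a limit pair whenever $v\in E$ and $|v|<\varepsilon\delta$. Choose $v_n\in E(x_n)$ tending to $v$, and put $x_n'=x_n+v_n$. By \eqref{eq:slow}, $\sigma_{p+1}(x_n')\leq2\sigma_{p+1}(x_n)\to0$. By \eqref{eq:lower}, $E(x_n')$ is defined for large $n$. A unit vector $u\in E(x_n)$ satisfies $|u|_{x_n'}\leq2/\delta$, so its distance to $E(x_n')$ tends to zero uniformly by \eqref{eq:dist}. Hence $E(x_n')\to E$, as claimed.

The step length $\varepsilon\delta$ depends only on $B$. Given $z\in y+E$, take $B$ containing the segment $[y,z]$ and apply the claim finitely many times. This shows that $(z,E)$ is a limit pair, which proves (2). By \eqref{eq:discs}, it also shows that $y+E$ is approachable.

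Finally, if $E+L(\gamma)E=\R^d$, then $\gamma(y+E)\subset\partial\Omega$ is transverse to $y+E$ and meets it. This contradicts Lemma \ref{lem:transverse} and proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:reductive} and Corollary \ref{cor:ranktwo}}

\begin{proof}[Proof of Theorem \ref{thm:reductive}]
Choose the Euclidean norm so that $H$ is stable under transposition \cite{Mos55}. Then $H=K\exp(\mathfrak a)K$, where $K=H\cap\mathrm O(d)$ and $\mathfrak a$ is the Lie algebra of a maximal split torus. Write $\R^d=\bigoplus V_\lambda$ for the weight decomposition under $\mathfrak a$. If $w\in H$ acts as $-1$ on $\mathfrak a$, then $wV_\lambda=V_{-\lambda}$.

Suppose that $\Omega\neq\R^d$, and take $x_n$ and $E$ from Proposition \ref{prop:boundary}. Let $x_n\in\gamma_n\mathcal C$ and $L(\gamma_n)=k_n\exp(a_n)k_n'$. After extraction, $k_n\to k$, and the set $\Lambda$ of weights with $\lambda(a_n)\geq0$ does not depend on $n$. Put $V_+=\bigoplus_{\lambda\in\Lambda}V_\lambda$. Every weight lies in $\Lambda$ or in $-\Lambda$, so
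$$
V_++wV_+=\R^d .
$$
For $v\in V_+$, the quantity $|k_nv|_{x_n}$ is comparable to $|\exp(-a_n)v|\leq|v|$. By \eqref{eq:dist}, $kv\in E$. Hence $E+hE=\R^d$ for $h=kwk^{-1}\in H$. This condition on $h$ is Zariski open, so it holds for some $h\in L(\Gamma)$. This contradicts Proposition \ref{prop:boundary}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ranktwo}]
We may assume that $G$ and the Zariski closure $H\leq G$ of $L(\Gamma)$ are connected. By Theorem \ref{thm:factors}, we may also assume that $\mathfrak h$ contains a simple subalgebra $\s$ of real rank two. If $H$ were not reductive, it would lie in a proper parabolic subgroup of $G$ defined over $\R$ \cite{BT}. The simple factors of such a subgroup have rank at most one, so $H$ is reductive.

A maximal split subalgebra of $\s$ is also maximal split in $\mathfrak h$ and in $\mathfrak g$. The Weyl group of $\s$ has order $6$, $8$ or $12$, and is contained in that of $G$, which has order $8$. So the two groups agree and contain $-1$, and Theorem \ref{thm:reductive} applies.

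For the last assertion, pass to a subgroup of index at most two and take $G=\SO(2,n)$ if $n\geq3$. The cases $n\leq2$ fall under Theorem \ref{thm:factors}.
\end{proof}

\section{The three-dimensional case}\label{sec:three}

It remains to prove Theorem \ref{thm:three}. The simple factors of a proper algebraic subgroup of $\SL_3(\R)$ have rank at most one. By Theorem \ref{thm:factors}, it is thus enough to derive a contradiction from the following assumption, kept throughout the section: \emph{$d=3$ and $L(\Gamma)$ is Zariski dense in $\SL_3(\R)$.}

By Fact \ref{fact:GH}, $\Gamma$ is then Zariski dense in $\SL_3(\R)\ltimes\R^3$. If $\Gamma$ contained a nontrivial translation, its translations would form a lattice of $\R^3$ by irreducibility. A proper orbit would force this lattice to have finite index in $\Gamma$, which is absurd. So $L$ is injective on $\Gamma$, and $L(\Gamma)$ is discrete by Fact \ref{fact:Aus}.

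\subsection{Half-planes outside the domain}

A \emph{half-plane} is a set $W=p+\R v+\R_{>0}w$ with $v,w$ independent. Its \emph{edge} is $p+\R v$, and its \emph{linear part} is $\vec W=\R v+\R_{>0}w$. Two half-planes are in \emph{general position} if the edge of each is transverse to the plane of the other. They \emph{cross} if in addition they intersect. Crossing is an open condition. If $\vec W$ and $\vec W'$ cross, then so do $W$ and $W'$, as one sees by going far along the line common to their planes.

\begin{prop}\label{prop:wings}
There is a half-plane $W_0\subset\R^3\setminus\Omega$ such that no two of its $\Gamma$-translates cross.
\end{prop}

\begin{proof}
The elements of $L(\Gamma)$ with real eigenvalues of distinct moduli are Zariski dense \cite{Pra}, so one of them has neither $1$ nor $-1$ as an eigenvalue. Taking its square, or the inverse of its square, we obtain $\gamma\in\Gamma$ which in suitable affine coordinates is
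$$
\gamma=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3),\qquad\lambda_1>1>\lambda_2>\lambda_3>0 .
$$
The plane $D=\{z_3=0\}$ is foliated by the lines $\ell_t=\{z_2=t,\ z_3=0\}$. Let
$$
O=\{t\in\R:\ell_t\cap\Omega\neq\varnothing\}.
$$
This set is open and $\lambda_2O=O$. It is nonempty, because $\Omega$ is connected and, by Theorem \ref{thm:convex}, lies in no half-space.

By Zariski density, choose $h\in\Gamma$, written $h(z)=(h_{ij})z+b$, such that:
\begin{itemize}
\item $h_{13}\neq0$ and $c:=h_{22}-h_{23}h_{12}/h_{13}\neq0$;
\item $h\ell_0$ is transverse to $D$, and $\ell_0$ is transverse to $hD$;
\item $\ell_0$ and $h\ell_0$ are skew.
\end{itemize}
Put $P=cO$ and $\Delta=\bigcup_{t\in P}\ell_t$.

We first show that $\Delta$ is approachable and disjoint from $\Omega$. Let $q=(q_1,q_2,0)$ range over a small compact neighborhood in $\Delta$ of a given point. We can fix $r$ such that $(r,q_2/c,0)\in\Omega$ for all these $q$. Set
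$$
z^{(n)}(q)=\bigl(r,\ q_2/c,\ (\lambda_3/\lambda_2)^n\theta_n\bigr),
$$
with $\theta_n$ to be chosen. The $i$-th coordinate of $\gamma^nh\gamma^{-n}z^{(n)}(q)$ is
$$
(\lambda_i/\lambda_2)^n\Bigl(h_{i2}q_2/c+h_{i3}\theta_n+\lambda_2^n(\lambda_1^{-n}h_{i1}r+b_i)\Bigr).
$$
Choose $\theta_n$ so that the first coordinate equals $q_1$. Then $\theta_n$ is an affine function of $q$ and tends to $-h_{12}q_2/(ch_{13})$. Consequently, uniformly in $q$,
$$
z^{(n)}(q)\to(r,q_2/c,0)\in\Omega,\qquad\gamma^nh\gamma^{-n}z^{(n)}(q)\to q .
$$
So $\Delta$ is approachable. The elements $\gamma^nh\gamma^{-n}$ are distinct since $h_{13}\neq0$, so properness on $\Omega$ gives $q\notin\Omega$.

Next we show that $\overline P$ contains a half-line. The line $\ell_t$ meets $hD$ in a single point, which lies on a line $h\ell_{\tau(t)}$. By the choice of $h$, the map $\tau$ is an affine bijection of $\R$ with $\tau(0)\neq0$. For $t\in P$, the line $h\ell_{\tau(t)}$ meets $\Delta$ transversally. By Lemma \ref{lem:transverse} it meets $\Omega$, so $\tau(t)\in O$. Thus $P$ is mapped into itself by
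$$
t\mapsto c\tau(t)=\alpha t+\beta,\qquad\alpha\beta\neq0 .
$$
Since $\lambda_2P=P$, the closed set $\overline P$ is mapped into itself by $t\mapsto\alpha t+\lambda_2^n\beta$ for all $n\in\Z$, and hence by $t\mapsto\alpha t$. A closed subsemigroup of the compact group $\R^*/\lambda_2^{\Z}$ is a subgroup, so the same is true of $t\mapsto\alpha^{-1}t$. It follows that $\overline P+\lambda_2^n\beta\subset\overline P$ for all $n$. As $0\in\overline P$, we conclude that $\R_{\geq0}\beta\subset\overline P$.

Let $W_0=\bigcup_{t>0}\ell_{t\beta}$. It lies in $\overline\Delta$, hence outside $\Omega$. If a translate of $W_0$ crossed $W_0$, the intersection would be an open interval not parallel to $\ell_0$. This interval would meet $\Delta$, contradicting Lemma \ref{lem:transverse}.
\end{proof}

\subsection{Forbidden directions}

Write $W_0=p_0+\R v_0+\R_{>0}w_0$. A \emph{wing} is a translate $W=gW_0$, marked by the element $g\in\Gamma$. It carries the data
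$$
p=gp_0,\qquad v=L(g)v_0,\qquad w=L(g)w_0,\qquad\phi=\det(v,w,\cdot),
$$
which we decorate with the same primes or indices as $W$, or with the index $g$.

For $x,y\in\Omega$, let $\sigma_1\geq\sigma_2\geq\sigma_3$ now denote the semi-axes of the unit ball of $|\cdot|_x$, measured in $|\cdot|_y$. Let $e_1,e_2,e_3$ be a corresponding $|\cdot|_y$-orthonormal basis. We have $\sigma_1\sigma_2\sigma_3=1$. Exchanging $x$ and $y$ replaces $\sigma_i$ by $1/\sigma_{4-i}$ and $\R e_i$ by $\R e_{4-i}$. The constants implied by $\asymp$ and $O(\cdot)$ below do not depend on $x$ and $y$.

\begin{lemma}\label{lem:good}
There are an open set $\mathcal C_1$, relatively compact in $\Omega$, and $\kappa>0$ with the following property. For all $x,y\in\Omega$ there are wings $W=gW_0$ and $W'=g'W_0$ such that
\begin{equation}\label{eq:good}
x\in g\mathcal C_1,\qquad y\in g'\mathcal C_1,\qquad|\phi'(v)|>\kappa\sigma_1,\qquad|\phi(v')|>\kappa/\sigma_3 .
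\end{equation}
\end{lemma}

\begin{proof}
We use a finite generic set, as in \cite{AMS}. For nonzero matrices $A$ and $B$, Zariski density gives $j,j'\in\Gamma$ with $\phi_{j'}(Av_j)\neq0$ and $\phi_j(Bv_{j'})\neq0$. By compactness, when $\|A\|=\|B\|=1$ we can take $j,j'$ in a fixed finite set $J$, with both quantities bounded away from zero. Choose $\mathcal C_1\supset J^{-1}\mathcal C$.

Let $x\in g_0\mathcal C$, $y\in g_0'\mathcal C$ and $A=L(g_0'^{-1}g_0)$. Then $\|A\|\asymp\sigma_1$ and $\|A^{-1}\|\asymp1/\sigma_3$. Apply the above to the normalizations of $A$ and $A^{-1}$, and take $g=g_0j$ and $g'=g_0'j'$.
\end{proof}

Call $(W,W')$ \emph{good} for $(x,y)$ if \eqref{eq:good} holds. This is an open condition on $(x,y)$, and it is equivalent to $(W',W)$ being good for $(y,x)$. The number of good pairs is uniformly bounded, by properness. For a good pair, set
$$
\nu=w-\frac{\phi'(w)}{\phi'(v)}\,v\in\vec W\cap\ker\phi',\qquad
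\nu'=w'-\frac{\phi(w')}{\phi(v')}\,v'\in\vec W'\cap\ker\phi .
$$
The numbers $\phi'(v),\phi'(w)$ are $O(\sigma_1)$, and $\phi(v'),\phi(w')$ are $O(1/\sigma_3)$. By \eqref{eq:good}, both fractions are bounded, so $|\nu|_x\asymp1$ and $|\nu'|_y\asymp1$. Cramer's relation among the four vectors $v,w,v',w'$ reads $\phi'(v)\nu=-\phi(v')\nu'$. The wings are in general position and their linear parts do not cross, so $\nu$ is not a positive multiple of $\nu'$. Therefore
\begin{equation}\label{eq:nu}
\nu=-\mu\nu',\qquad0<\mu\asymp\frac1{\sigma_1\sigma_3}=\sigma_2,\qquad|\nu|_x\asymp1,\qquad|\nu|_y\asymp\sigma_2 .
\end{equation}
Let $\mathcal N(x,y)$ be the convex hull of the vectors $\nu$ over all good pairs for $(x,y)$.

\begin{lemma}\label{lem:forbidden}
There is $T>1$ such that, whenever $\sigma_1\geq T$, $\sigma_2\leq1$ and $\eta\in\mathcal N(x,y)$:
\begin{enumerate}
\item the $|\cdot|_y$-distance from $\eta$ to $\R e_1$ is at least $\sigma_2/T$;
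\item $y\neq x+t\eta$ for every $t\geq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples $(x_n,y_n,\eta_n)$ with $T=n$. In particular $\sigma_1\to\infty$ and $\sigma_2\leq1$. We pass to subsequences freely, and omit the index $n$ from the $\sigma_i$, the $e_i$ and the wings. Acting by $\Gamma$, we may assume that $y_n\to y\in\Omega$. We may also assume that the good pairs are $(W_j,W_j')$ for $1\leq j\leq m$, with $m$ and the $W_j'$ independent of $n$, and that
$$
e_1\to u,\qquad\nu_j/\sigma_2\to\bar\nu_j\neq0,\qquad
\eta_n/\sigma_2\to\bar\eta\in\operatorname{conv}(\bar\nu_1,\dots,\bar\nu_m).
$$

The vectors $v_j$ and $p_j-x_n$ are bounded for $|\cdot|_{x_n}$, so their $e_i$-coordinates are $O(\sigma_i)$. By \eqref{eq:good}, $v_j/\sigma_1$ tends to a nonzero multiple of $u$, and $\phi_j'(u)\neq0$. Since $\phi_j'(\bar\nu_j)=0$, the vectors $u$ and $\bar\nu_j$ are independent. Hence
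$$
\vec W_j\to Q_j:=\R u+\R_{>0}\bar\nu_j .
$$
Subtracting a bounded multiple of $v_j$ cancels the $e_1$-coordinate of $p_j-x_n$. So
\begin{equation}\label{eq:edge}
\text{the edge of $W_j$ passes within distance $O(\sigma_2)$ of $x_n$.}
\end{equation}

By Zariski density, there is a wing $W^*$, independent of $n$, in general position with every $Q_j$. Its linear part crosses no $\vec W_j$, so it is disjoint from every $Q_j$. The set $\vec W^*+\R u$ is an open half-space $\{\psi<0\}$, where $\psi$ is a linear form with kernel $\R u+\R v^*$. Disjointness gives $\psi(\bar\nu_j)\geq0$, and general position gives $\psi(\bar\nu_j)\neq0$. Thus $\psi(\bar\eta)>0=\psi(u)$, and (1) holds for large $n$.

It is therefore (2) that fails: $y_n=x_n+t_n\eta_n$ with $t_n\to\infty$. Put $s_n=t_n\sigma_2$, so that $(x_n-y_n)/s_n\to-\bar\eta$. The numbers $s_n$ are bounded away from zero, by \eqref{eq:slow} and $\sigma_1\to\infty$. Since $\sigma_2/s_n\to0$, \eqref{eq:edge} gives
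$$
(W_j-y_n)/s_n\to Q_j-\bar\eta .
$$
Let $Z$ be the closed convex hull of these limiting half-planes. As $\psi(\bar\nu_j)>0$ for all $j$, the set $Z$ is a wedge of angle less than $\pi$, possibly zero. Its boundary is the union of the edge $\R u-\bar\eta$ and at most two of the $Q_j-\bar\eta$. Moreover $0\in Z$, and $0$ is not on the edge.

Suppose first that $s_n\to s<\infty$. The boundary of $y+sZ$ consists of limits of points of wings, so it misses $\Omega$. Since $\Omega$ is connected and $y\in\Omega\cap(y+sZ)$, we get $\Omega\subset y+sZ$. This contradicts Theorem \ref{thm:convex}, applied to the convex hull of $\Omega$.

Suppose now that $s_n\to\infty$. Choose $W^*$ again, with the further generic property that $v^*\notin\R u+\R\bar\eta$. The line $\R v^*$ meets $Z$, is not contained in $Z$, and misses its edge. So it passes transversally through some $Q_j-\bar\eta$. Nearby parallel lines do too, hence $\vec W^*$ crosses $Q_j-\bar\eta$. But $(W^*-y_n)/s_n\to\vec W^*$, so $W^*$ crosses $W_j$ for large $n$. This contradicts Proposition \ref{prop:wings}.
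\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

\begin{proof}
By Proposition \ref{prop:orbit}, fix $y\in\Omega$ with a proper orbit. For $x=gx_0$ with $g\in\Gamma$ and $x_0\in\mathcal C$, we have
$$
|y-x|_x=|g^{-1}y-x_0|_{x_0},\qquad\sigma_1\asymp\|L(g)\|,\qquad1/\sigma_3\asymp\|L(g)^{-1}\|,
$$
with constants depending on $y$. All three quantities tend to infinity as $x$ leaves the compact subsets of $\Omega$. For the first, this is properness of the orbit. For the others, it holds because $L$ is injective with discrete image. Choose a compact smooth three-dimensional submanifold of $\Omega$, containing $y$ in its interior, such that the three quantities are as large as needed on its boundary $\Sigma$.

Since goodness is an open condition, a partition of unity gives a continuous map $\eta\colon\Sigma\to\R^3$ with $\eta(x)\in\mathcal N(x,y)$. By \eqref{eq:nu}, $|\eta|_x=O(1)$. An equality $y-x=t\eta(x)$ with $t>0$ would therefore force $t$ to be large. Cover $\Sigma$ by the closed sets
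$$
\Sigma_-=\{\sigma_2\leq1\},\qquad\Sigma_+=\{\sigma_2\geq1\}.
$$
On $\Sigma_-$, the line $\R e_1$ varies continuously. Lemma \ref{lem:forbidden} gives $\eta\notin\R e_1$ and $y-x\notin\R_{>0}\eta$.

On $\Sigma_+$, the line $\R e_3$ varies continuously. By \eqref{eq:nu}, $\eta=-\mu\eta'$ with $\eta'\in\mathcal N(y,x)$ and $\mu\asymp\sigma_2\geq1$. Lemma \ref{lem:forbidden}, applied to $(y,x)$, gives $\eta\notin\R e_3$. It also gives $y-x\notin\R_{>0}\eta$, because $y-x=t\eta$ means $x=y+t\mu\eta'$.

On $\Sigma_-\cap\Sigma_+$ we have $\sigma_2=1$, and the $e_3$-coordinate of $\eta$ is $O(\sigma_3)$, hence small. By Lemma \ref{lem:forbidden}(1), its $e_2$-coordinate is nonzero. So $e_1,\eta,e_3$ form a basis there.

Consider the oriented plane bundle $\xi=\R^3/\R\eta$ over $\Sigma$. It is the pullback of $TS^2$ by $\eta/|\eta|$. The straight-line homotopy from $\eta(x)$ to $x-y$ avoids zero, and $\Sigma$ bounds a compact region containing $y$. So $\eta/|\eta|$ has degree one, and the Euler number of $\xi$ is $2$.

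On the other hand, $e_1$ defines a line subbundle of $\xi$ over $\Sigma_-$, and $e_3$ defines one over $\Sigma_+$. They are transverse over the closed set $\Sigma_-\cap\Sigma_+$, so $\xi$ has a metric for which they are orthogonal there. The first subbundle and the orthogonal complement of the second then glue to a line subbundle over $\Sigma$. An oriented plane bundle with a line subbundle has Euler class of order at most two, hence Euler number $0$. This contradiction proves the theorem.
\end{proof}

\end{document}
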